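\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\G{\Gamma}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\pa{\partial}
\def\cQ{\mathcal{Q}}
\def\cD{\mathcal{D}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{Any biclique of power residues has a side\\ on a hypersurface of cube--root degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
Let $\G$ be a proper subgroup of $\F_p^*$, and let $F(x,y)$ be a squarefree polynomial in two groups of variables which is not of the form $F_1(x)F_2(y)$. The degree and the number of variables are fixed but arbitrary. We show that if $F(A\times B)\subseteq\G\cup\{0\}$, then $A$ or $B$ lies on a hypersurface of degree at most $|\G|^{1/3+o(1)}$. It follows that if such a polynomial over $\Z$ takes only square values on a product of two sets of integer points of height at most $X$, then one of the sets lies on a hypersurface of degree at most $(\log X)^{1/2+o(1)}$.
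}

\section{Introduction}

Let $p$ be a prime and let $\G$ be a proper subgroup of $\F_p^*$. S\'ark\"ozy \cite{Sarkozy} conjectured that for large $p$ the quadratic residues are not of the form $A+B$ with $|A|,|B|>1$, and Shparlinski \cite{Shparlinski} studied the same question for general $\G$. Shkredov \cite{Shkredov} ruled out such decompositions for all sufficiently large subgroups with $|\G|\le p^{2/3-\eps}$. After the work of Hanson and Petridis \cite{HP}, the conjecture was proved by Kalmynin \cite{Kalmynin}, and the case of an arbitrary proper subgroup was settled by Rudnev and Tyrrell \cite{RT}.

Behind these results stands a harder question: how large can $A$ and $B$ be if we only know that $A+B\subseteq\G$? A weak form of the Paley graph conjecture predicts that $\min\{|A|,|B|\}\le p^{o(1)}$. The inequality of Hanson and Petridis is $|A||B|\le|\G|$, and for small subgroups a power saving was noted in \cite{Shkredov}. Recently Cochrane \cite{Cochrane} passed the square--root barrier for all subgroups.

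\begin{theorem}[Cochrane]\label{t:C}
If $A,B\subseteq\F_p$ and $A+B\subseteq\G\cup\{0\}$, then $\min\{|A|,|B|\}<10|\G|^{2/5}$.
\end{theorem}

The same question makes sense for $A\subseteq\F_p^n$ and $B\subseteq\F_p^r$, with $a+b$ replaced by an inner product, a distance, a determinant or any other polynomial $F(a,b)$. Cardinality is then the wrong thing to bound. For example, if $F=\langle x,y\rangle+1$ takes values in $\G$, the classical bilinear estimate gives $|A||B|\ll p^n$, and this is attained by a pair of orthogonal subspaces. One should ask instead whether large configurations satisfy algebraic equations. For a finite nonempty set $A$ in an affine space put
$$
\deg A=\min\{\deg P~:~P\neq0,\ P \mbox{ vanishes on } A\}\,.
$$
On the line $\deg A=|A|$. In dimension $n$ one always has $\deg A\ll|A|^{1/n}$, and sets in general position have $\deg A\gg|A|^{1/n}$. So the classical estimate corresponds to the degree $\sqrt p$. Our main theorem replaces the square root by the cube root in all dimensions at once.

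\begin{theorem}\label{t:main}
Let $n,r,d$ be positive integers and $\eps>0$. Let $\G$ be a proper subgroup of $\F_p^*$ of order $t\ge t_0(n,r,d,\eps)$. Let $F\in\F_p[x_1,\dots,x_n,y_1,\dots,y_r]$ be a squarefree polynomial of degree at most $d$ which is not of the form $F_1(x)F_2(y)$. Suppose that $A\subseteq\F_p^n$ and $B\subseteq\F_p^r$ are nonempty and
$$
F(a,b)\in\G\cup\{0\}\qquad\mbox{for all } a\in A,\ b\in B\,.
$$
Then $\min\{\deg A,\deg B\}\le t^{1/3+\eps}$. More precisely, if $\deg A,\deg B\ge t^{\eps}$, then
\begin{equation}\label{f:main}
(\deg A)^2\deg B\le t^{1+\eps}\,.
\end{equation}
\end{theorem}

No smoothness or curvature assumption is made on $F$, and the products $F_1(x)F_2(y)$ obviously have to be excluded. For $n=r=1$ and $F=x+y$ the theorem lowers the exponent in Theorem \ref{t:C} to $1/3+\eps$. The general case does not follow from the one--dimensional one by restriction to curves, because a set in general position has only boundedly many points on each curve of bounded degree.

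\bigskip

The quantity $\deg A$ behaves well under reduction modulo primes, and this leads to a result over the integers. Gyarmati \cite{Gyarmati} showed that if $A,B\subseteq\{1,\dots,X\}$ and $A+B$ consists of squares, then $\min\{|A|,|B|\}\ll\log X$. We obtain nearly the square root of this bound, again in every dimension.

\begin{theorem}\label{t:Z}
Let $F\in\Z[x_1,\dots,x_n,y_1,\dots,y_r]$ be squarefree over $\mathbb{Q}$ and not of the form $F_1(x)F_2(y)$. Let $X\ge3$, and let $A\subset\Z^n$, $B\subset\Z^r$ be nonempty sets of points with coordinates in $[-X,X]$. If $F(a,b)$ is a perfect square for all $a\in A$, $b\in B$, then for every $\eps>0$
$$
\min\{\deg A,\deg B\}\ll_{F,\eps}(\log X)^{1/2+\eps}\,.
$$
\end{theorem}

We do not reach the conjectured exponent $o(1)$ in Theorem \ref{t:main}, and we obtain no cancellation in the corresponding character sums.

The proof builds on \cite{HP} and \cite{Cochrane}. As in \cite{HP}, we use an exponent slightly larger than $t$. From \cite{Cochrane} we take three ideas: to index products of powers by a grid over $B$, to multiply them by polynomials of low degree on this grid, and to turn one differential relation into many so as to find a relation of small degree. Multipliers of low degree play a similar role in Lewko's incidence theorem \cite{Lewko}.

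Cochrane works with two linear factors and uses explicit binomial identities. We need arbitrarily many factors and arbitrary $F$, and the main new ingredient is Proposition \ref{p:main}. It says that the products attached to the grid satisfy no partial differential equation of a certain shape, up to order almost $t$. It is proved by adding $n$ factors at a time and examining the equation at the points where the $n$ new hypersurfaces cross. The information from these points is combined by Lemma \ref{l:Frob}, which uses the Frobenius map to move multiplicities from one group of variables to the other.

\section{Definitions and preliminaries}

By $\K$ we denote an algebraically closed field of characteristic $p$. For $\gamma\in\Z^n$ let $|\gamma|$ be the sum of its coordinates. The symbols $\pa_i$ and $\pa^\gamma$ stand for derivatives in $x$, and $x^q$ means $(x_1^q,\dots,x_n^q)$ when $q$ is a power of $p$. A polynomial has {\it multiplicity at least $M$} at $z$ if its expansion in powers of $x-z$ has no terms of degree less than $M$. The constants in $\ll$, $\gg$ and $O(\cdot)$ may depend on the numbers of variables, on $d$ and on $\eps$, but never on $p$.

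The number $\deg B$ does not change when the ground field is extended. Specializing the variables one group at a time, we also see that
\begin{equation}\label{f:power}
\deg(B^m)\ge\deg B
\end{equation}
for every Cartesian power $B^m$.

In characteristic zero the first lemma is due to Waldschmidt and Skoda. The proof in characteristic $p$ is a special case of an argument of Hochster and Huneke \cite{HH}.

\begin{lemma}\label{l:WS}
Let $P\in\K[x_1,\dots,x_n]$ be a nonzero polynomial of degree at most $D$ with multiplicity at least $M>0$ at each point of a set $Z$. Then some nonzero polynomial of degree at most $nD/M$ vanishes on $Z$.
\end{lemma}
\begin{proof}
Let $q$ be a power of $p$ and $l=\lceil nq/M\rceil$. For $z\in Z$ the polynomial $P^l$ has multiplicity at least $nq$ at $z$, so it lies in the ideal generated by the $x_i^q-z_i^q$. The monomials $x^\gamma$ with $\gamma\in[0,q)^n$ form a basis of $\K[x]$ over $\K[x^q]$. Writing $P^l=\sum_\gamma x^\gamma P_\gamma(x^q)$, we therefore have $P_\gamma(z^q)=0$ for all $\gamma$. Take a nonzero $P_\gamma$ and replace its coefficients by their $q$-th roots. The result vanishes on $Z$, and its degree is an integer not exceeding $nD/M+D/q$. It remains to take $q$ large.
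\end{proof}

The next lemma concerns a family of polynomials in $x$ which depends on a parameter $v$ with small degree. Apart from a hypersurface of parameters, its points of high multiplicity stay on one fixed hypersurface.

\begin{lemma}\label{l:Frob}
Let $R,e$ be positive integers and $\la\ge1$, with
$$
4ne<R\,,\qquad 2(5n\la)^nR\le p\,.
$$
Let $s\in\K[x_1,\dots,x_n,v_1,\dots,v_N]$ be nonzero, $\deg_xs\le\la R$ and $\deg_vs\le e$. Then there are nonzero polynomials $P(x)$ and $W(v)$ with
$$
\deg P\le4n\la\,,\qquad\deg W\le4N(5n\la)^ne\,,
$$
such that $P(z)W(b)=0$ whenever $s(\cdot,b)$ has multiplicity at least $R$ at $z$.
\end{lemma}
\begin{proof}
Put $l=\lceil np/R\rceil\le2np/R$ and write
$$
s^{2l}=\sum_{\gamma\in[0,p)^n}x^\gamma S_\gamma(x^p,v)\,.
$$
Fix a nonzero component $S(w,v)=S_\gamma(w,v)$. Then $\deg_wS\le4n\la$ and $\deg_vS\le2le<p$.

Let $(z,b)$ be a pair as in the statement. Denote by $I_z$ and $I_b$ the ideals generated by the coordinates of $x-z$ and of $v-b$. We have $s\in I_b+I_z^R$, so
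$$
s^{2l}\in I_b^l+I_z^{lR}\subseteq I_b^l+(x_1^p-z_1^p,\dots,x_n^p-z_n^p)\,.
$$
The last ideal is generated by elements of $\K[x^p,v]$. Hence $S(z^p,\cdot)$ has multiplicity at least $l$ at $b$.

Now we use generalized Wronskians, as in \cite{Roth}. Write $S=\sum_{i=1}^MP_i(w)Q_i(v)$, where $P_i\ne0$, the $Q_i$ are linearly independent over $\K$, and $M\le(5n\la)^n\le l/2$. Since $\deg Q_i<p$, the $Q_i$ remain independent over $\K(v^p)$. Let $T_j$ be the $\K(v)$--span of the vectors $(\pa_v^\mu Q_i)_{i\le M}$ with $|\mu|\le j$. If $T_j=T_{j+1}$, then $T_j$ is stable under differentiation, so its reduced echelon basis has entries in $\K(v^p)$. By the independence of the $Q_i$ this forces $\dim T_j=M$. Therefore $\dim T_{M-1}=M$, and some determinant
$$
\Delta(v)=\det(\pa_v^{\mu_j}Q_i)_{i,j\le M}\,,\qquad|\mu_j|<M\,,
$$
is nonzero. Its degree is at most $2leM$.

If $P_1(z^p)\ne0$, then replacing $Q_1$ by $S(z^p,\cdot)$ multiplies $\Delta$ by a nonzero constant. So $\Delta$ has multiplicity at least $l-M\ge l/2$ at $b$. By Lemma \ref{l:WS} all such $b$ are zeros of a nonzero polynomial $W$ of degree at most $4NeM$. Finally, define $P$ by $P(x)^p=P_1(x^p)$.
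\end{proof}

The last lemma takes the place of the recurrences in \cite{Cochrane}. It shows that, once multipliers of degree $e$ are allowed, a whole box of derivatives of side $e$ costs little more than a single one.

\begin{lemma}\label{l:upper}
Let $f_1,f_2\in\K[x_1,\dots,x_\nu,u_1,\dots,u_M]$ have degree at most $D$ in $u$. Let $1\le e\le H$ and $s_1,s_2\ge\nu e$ be integers, and put $G=f_1^{s_1}f_2^{s_2}$. Then for every $z\in\K^\nu$ the polynomials
$$
q(u)\,\pa^\gamma G(z,u)\,,\qquad\deg q\le e\,,\quad|\gamma|\le H\,,
$$
span a space of dimension $O_{\nu,M,D}\big((H/e)^\nu e^M\big)$.
\end{lemma}
\begin{proof}
We may assume $z=0$. Put $\sigma=\lfloor H/e\rfloor+1$, choose distinct $c_1,\dots,c_\sigma\in\K$, and let $\eta$ be an indeterminate. Reduce $G$ modulo the $\nu$ monic polynomials $\prod_{k\le\sigma}(x_i-\eta c_k)^e$. The remainder has the form
$$
\sum_{\gamma\in[0,\sigma e)^\nu}G_\gamma(\eta,u)\,x^\gamma\,,\qquad G_\gamma\in\K[\eta,u]\,,
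$$
and $\pa^\gamma G(0,u)=\gamma!\,G_\gamma(0,u)$. Rank does not increase under specialization, so it is enough to bound the dimension of the $\K(\eta)$--span of the $qG_\gamma$.

By the Chinese remainder theorem, the $G_\gamma$ span the same space over $\K(\eta)$ as the Taylor coefficients of $G$ with indices in $[0,e)^\nu$ at the $\sigma^\nu$ points $w\in\{\eta c_1,\dots,\eta c_\sigma\}^\nu$. For a fixed $w$, each of these coefficients equals
$$
f_1(w,u)^{s_1-\nu e}f_2(w,u)^{s_2-\nu e}
$$
times a polynomial in $u$ of degree at most $2\nu De$. After multiplication by all $q$, each point $w$ thus contributes dimension $O(e^M)$.
\end{proof}

\section{The proof of Theorem \ref{t:main}}

Call a polynomial $F\in\K[x_1,\dots,x_n,y_1,\dots,y_r]$ {\it transversal} if there are $z^*\in\K^n$ and $y^*_1,\dots,y^*_n\in\K^r$ such that
\begin{equation}\label{f:transversal}
F(z^*,y^*_l)=0\,,\quad\nabla_yF(z^*,y^*_l)\ne0\quad(l\le n)\,,\qquad\det\big(\pa_kF(z^*,y^*_l)\big)_{k,l\le n}\ne0\,.
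\end{equation}
The general case will be reduced to this one. Fix a transversal $F$ of degree at most $d$ and a finite nonempty set $B\subset\K^r$.

Put $N=nr$. A {\it block} is a tuple $v=(v_1,\dots,v_n)$ of $n$ vectors, each consisting of $r$ variables. For a tuple $u=(u_1,\dots,u_i)$ of blocks, put
$$
\Phi(x,v)=\prod_{l=1}^nF(x,v_l)\,,\qquad f(x,u)=\prod_{k=1}^i\Phi(x,u_k)\,.
$$
We evaluate $u$ on the grid $\Omega_i=(B^n)^i$. Given a positive integer $\tau$, we write $g_b(x)=f(x,b)^\tau$ for $b\in\Omega_i$.

For each $l\le n$ choose a nonzero coordinate of $\nabla_yF(z^*,y^*_l)$, and {\it mark} the corresponding variable of the $l$-th vector of the {\it first} block. Let $\cQ_i(e)$ be the space of polynomials of degree at most $e$ in the $iN-n$ unmarked variables. Let $\cD_i(h,e)$ be the $\K(x)$--space of operators
$$
L=\sum_{|\gamma|\le h}L_\gamma(x,u)\,\pa^\gamma\,,\qquad L_\gamma\in\K(x)\otimes\cQ_i(e)\,.
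$$
Operators are treated as formal expressions and multiplied by the Leibniz rule. Their principal symbols multiply, so there are no zero divisors. We call $L$ a {\it relation} if $\sum_\gamma L_\gamma(x,b)\,\pa^\gamma g_b=0$ for all $b\in\Omega_i$.

The following proposition is the core of the paper.

\begin{proposition}\label{p:main}
Let $m,e,\tau,\la$ be positive integers, with $\la$ sufficiently large in terms of $n,r,d,m$. Put $R_m=2\la^me$ and suppose that
\begin{equation}\label{f:cond}
\deg B>\la^{n+1}e\,,\qquad\la^nR_m\le\tau\le3p/4\,.
\end{equation}
Then $\cD_m(R_m-1,e)$ contains no nonzero relation.
\end{proposition}
\begin{proof}
Put $R_i=2\la^ie$, $e_i=4^{m-i}e$ and $c_0=2^{-mN}$. We show by induction on $i\le m$ that $\cD_i(R_i-1,e_i)$ contains no nonzero relation. Implied constants depend only on $n,r,d,m$.

\medskip
{\it The case $i=1$.} Let $L\in\cD_1(R_1-1,e_1)$ be nonzero, of order $j$. We may assume that its coefficients are polynomials. By (\ref{f:transversal}), the variables $x$, the unmarked variables and the functions $U_l=F(x,v_l)$ form a system of local coordinates at the point $(z^*,y^*_1,\dots,y^*_n)$. In these coordinates the coefficients of $L$ do not involve $U$, and
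$$
\pa_k=\pa_k'+\sum_l(\pa_kU_l)\,\frac{\pa}{\pa U_l}\,,
$$
where $\pa'_k$ is the derivative with $U$ fixed. So the part of $L\Phi^\tau$ of degree $n\tau-j$ in $U$ equals $S(\pa_U)(U_1\cdots U_n)^\tau$. Here $S$ is obtained from the principal symbol of $L$ by the linear substitution with the invertible matrix $(\pa_kU_l)|_{U=0}$, and hence $S\ne0$. Since $j\le\tau<p$, distinct monomials of $S$ produce distinct nonzero monomials in $U$. Thus $L\Phi^\tau\ne0$.

We have $L\Phi^\tau=\Phi^{\tau-j}\Psi$ for a polynomial $\Psi$, and
$$
\deg_v(\Phi\Psi)\le e_1+ndR_1<\deg B\,.
$$
By (\ref{f:power}) there is $b\in B^n$ with $(\Phi\Psi)(x,b)\ne0$. So $L$ is not a relation.

\medskip
Now let $i<m$ and assume the assertion for $i$. Suppose that $\cD_{i+1}(R_{i+1}-1,e_{i+1})$ contains a nonzero relation $L_0$. For the rest of the proof write
$$
R=R_i\,,\qquad h=R/2\,,\qquad\cQ=\cQ_i(e_i)\,,\qquad Q=\dim\cQ\,.
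$$
By (\ref{f:cond}) we have $\la^{n+1}R\le\tau$. In particular $2R_{i+1}\le\tau$ and $\tau+R<p$.

\medskip
{\it Step 1: a relation of small degree in $x$.} The space $\cD=\cD_{i+1}(2R_{i+1},2e_{i+1})$ contains the space of relations $\cD_{i+1}(R_{i+1},e_{i+1})L_0$, whose dimension is at least $c_0\dim\cD$. Hence the relations in $\cD$ are cut out by the equations attached to at most $(1-c_0)\dim\cD$ points $b$, all with $g_b\ne0$. After division by $f(x,b)^{\tau-2R_{i+1}}$, such an equation has polynomial coefficients of degree at most $D_1=O(R_{i+1})$.

Look for a solution whose coefficients are polynomials of degree at most $D_2$ in $x$. Over $\K$ there are $\binom{D_2+n}{n}\dim\cD$ unknowns and at most $(1-c_0)\binom{D_1+D_2+n}{n}\dim\cD$ equations. So there is a nonzero solution when $D_2$ is a large constant multiple of $D_1$. We have found a nonzero relation $L$ with polynomial coefficients, of some order $j$, such that
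\begin{equation}\label{f:L}
j\le\tau\,,\qquad\deg_xL_\gamma=O(\la R)\,,\qquad\deg_uL_\gamma\le e_i/2\,.
\end{equation}

\medskip
{\it Step 2: the induction hypothesis nearly holds at most points.} For $z\in\K^n$ let $\kappa(z)$ be the dimension of the space of operators
$$
T=\sum_{|\gamma|<h}q_\gamma(u)\,\pa^\gamma\,,\qquad q_\gamma\in\cQ\,,
$$
such that $\sum_\gamma q_\gamma(b)\,\pa^\gamma g_b(z)=0$ for all $b\in\Omega_i$. Call $z$ {\it bad} if
$$
\kappa(z)\ge\tfrac12\,c_0\,Q\,(R/2n)^n\,.
$$
We claim that the bad points are zeros of a nonzero polynomial $P_0$ of degree $O(1)$.

Consider the matrix whose rows are indexed by $b\in\Omega_i$, whose columns are indexed by the operators $q\,\pa^\gamma$, with $q$ a monomial of $\cQ$ and $|\gamma|<R$, and whose entries are the polynomials $q(b)\,(f^{R-\tau}\pa^\gamma f^\tau)(x,b)$. By the induction hypothesis its columns are independent. Let $\Delta(x)$ be a nonzero maximal minor. Then $\deg\Delta=O(QR^{n+1})$.

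For an operator $T$ counted by $\kappa(z)$, put
$$
\widetilde T=\sum_{|\mu|<h}\frac{(z-x)^\mu}{\mu!}\,\pa^\mu T\,.
$$
This operator has order less than $R$, so it defines a combination of the columns. Every entry of this combination has multiplicity at least $h$ at $z$. Indeed, if $f(z,b)\ne0$, this follows from Taylor's formula, since $\widetilde Tg_b$ differs from $(Tg_b)(z)=0$ by terms of degree at least $h$ in $x-z$. If $f(z,b)=0$, we use instead that $f^{R-\tau}\pa^{\mu+\gamma}f^\tau$ is divisible by $f^{R-|\mu|-|\gamma|}$. Each term of the entry then has multiplicity at least $R-|\gamma|\ge h$.

Take a basis of the operators counted by $\kappa(z)$, extend it to a basis of the $\K$--span of all the $q\,\pa^\gamma$, and replace its first $\kappa(z)$ elements $T$ by $\widetilde T$. This last change is given by a polynomial matrix which is the identity at $x=z$. Hence $\Delta$ has multiplicity at least $h\kappa(z)$ at $z$. At a bad point this is $\gg QR^{n+1}$, and the claim follows from Lemma \ref{l:WS}.

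\medskip
{\it Step 3: the indicial equation at a crossing.} Let $v\in B^n$, and let $z$ be a point which is not bad and satisfies
\begin{equation}\label{f:crossing}
F(z,v_l)=0\quad(l\le n)\,,\qquad\mathrm{Jac}(z,v):=\det\big(\pa_kF(z,v_l)\big)\ne0\,.
\end{equation}
Let $L_v$ be the operator $L$ with the last block set equal to $v$. We claim that the coefficients of order $j$ of $L_v$ have multiplicity at least $R/4n$ at $z$. We may assume that $L_v\ne0$.

The functions $U_l=F(x,v_l)$ are local coordinates at $z$, and we work in $\K[[U]]$. Order $\Z^n$ first by $|\cdot|$ and then lexicographically. Let $\mathcal W\subseteq\cQ^*\otimes\K[[U]]$ be the $\K$--span of the series $\mathrm{ev}_b\otimes g_b$, $b\in\Omega_i$, where $\mathrm{ev}_b$ is evaluation at $b$. For $|\mu|<h$ let $E_\mu\subseteq\cQ^*$ be the space of coefficients of $U^\mu$ in those elements of $\mathcal W$ which contain no smaller monomial. The image of $\mathcal W$ modulo terms of degree at least $h$ has dimension $\sum\dim E_\mu$, and its annihilator has dimension $\kappa(z)$. Therefore
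\begin{equation}\label{f:codim}
\sum_{|\mu|<h}\operatorname{codim}E_\mu=\kappa(z)\,.
\end{equation}

Put $\theta_l=U_l\,\pa/\pa U_l$ and $(\theta)_\gamma=\prod_l\theta_l(\theta_l-1)\cdots(\theta_l-\gamma_l+1)$. Since $U^a\pa_U^\gamma=U^{a-\gamma}(\theta)_\gamma$, we can write
$$
L_v=\sum_{|\gamma|\le j}\ \sum_{a\ge0}\ell_{\gamma,a}(u)\,U^a\pa_U^\gamma=\sum_{\delta\in\Z^n}U^\delta\pi_\delta(\theta)\,,\qquad\pi_\delta(\theta)=\sum_\gamma\ell_{\gamma,\delta+\gamma}(u)\,(\theta)_\gamma\,,
$$
where $\ell_{\gamma,a}\in\cQ_i(e_i/2)$. The polynomials $(\theta)_\gamma$ are linearly independent, so $\pi_{a-\gamma}\ne0$ whenever $\ell_{\gamma,a}\ne0$. Let $\delta$ be the least index with $\pi_\delta\ne0$. It exists because all coordinates of the indices that occur are at least $-j$.

For every $q\in\cQ_i(e_i/2)$ the operator $qL_v$ has coefficients in $\cQ\otimes\K[[U]]$. Since $L$ is a relation, $qL_v$ annihilates $(U_1\cdots U_n)^\tau\,\mathcal W$ under the pairing of $\cQ$ with $\cQ^*$. Comparing the least terms, we see that $q\,\pi_\delta(\boldsymbol\tau+\mu)$ is orthogonal to $E_\mu$, where $\boldsymbol\tau=(\tau,\dots,\tau)$. Consequently
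\begin{equation}\label{f:dichotomy}
\pi_\delta(\boldsymbol\tau+\mu)\ne0\quad\Longrightarrow\quad\operatorname{codim}E_\mu\ge\dim\cQ_i(e_i/2)\ge c_0Q\,.
\end{equation}

Let $\delta^-$ have coordinates $\max\{-\delta_l,0\}$. Every $\gamma$ occurring in $\pi_\delta$ satisfies $\gamma\ge\delta^-$ coordinatewise. Hence
$$
\pi_\delta=(\theta)_{\delta^-}\,\pi\,,\qquad\pi\ne0\,,\qquad\deg_\theta\pi\le j-|\delta^-|\le j+|\delta|\,.
$$
The factor $(\theta)_{\delta^-}$ does not vanish at $\boldsymbol\tau+\mu$ for $|\mu|<h$, because $j\le\tau$ and $\tau+h<p$. Put $\sigma=\lceil h/n\rceil$, so that all $\mu\in[0,\sigma)^n$ have $|\mu|<h$. If $\deg_\theta\pi\le\sigma/2$, then by the Schwartz--Zippel lemma $\pi(\boldsymbol\tau+\mu)\ne0$ for at least $\sigma^n/2$ of these $\mu$. By (\ref{f:codim}) and (\ref{f:dichotomy}) the point $z$ would then be bad. Hence $j+|\delta|>\sigma/2\ge R/4n$.

Now if $|\gamma|=j$ and $\ell_{\gamma,a}\ne0$, then $|a|-j\ge|\delta|$ by the choice of $\delta$, so $|a|>R/4n$. The coefficients of order $j$ in the coordinates $x$ are $\K[[U]]$--linear combinations of those in the coordinates $U$. This proves the claim.

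\medskip
{\it Step 4: the contradiction.} Choose $\gamma$ with $|\gamma|=j$ and $L_\gamma\ne0$. Expand $L_\gamma$ in the variables of the first $i$ blocks, and let $s(x,v)$ be a nonzero coefficient. We apply Lemma \ref{l:Frob} to $s$, with $\lceil R/4n\rceil$, $e_i/2$ and $O(\la)$ in place of $R$, $e$ and $\la$. For large $\la$ its hypotheses follow from (\ref{f:L}) and from $2\la e\le R\le p/\la^{n+1}$. Together with Steps 2 and 3, this gives nonzero polynomials $P_1(x)=P_0(x)P(x)$ and $W(v)$ such that
$$
\deg P_1=O(\la)\,,\qquad\deg W=O(\la^ne)\,,
$$
and $P_1(z)W(v)=0$ for all solutions of (\ref{f:crossing}) with $v\in B^n$.

By (\ref{f:transversal}), the variety $\{(x,v):F(x,v_l)=0,\ l\le n\}$ is smooth of dimension $N$ at $(z^*,y^*_1,\dots,y^*_n)$, and its projections to $x$ and to $v$ have surjective differentials there. Let $Z$ be its component through this point. Then $Z$ has degree at most $d^n$ and dominates both factors. In particular $P_1\cdot\mathrm{Jac}$ does not vanish identically on $Z$.

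The closure of $Z$ in $\mathbb P^n\times\mathbb P^N$ maps onto $\mathbb P^N$. Its points which lie at infinity or satisfy $P_1\cdot\mathrm{Jac}=0$ form a closed set of dimension less than $N$, whose degree is $O(\la)$ by B\'ezout's theorem. So the image of this set lies in a hypersurface of degree $O(\la)$. In other words, there is a nonzero polynomial $W_1(v)$ of degree $O(\la)$ such that, whenever $W_1(v)\ne0$, the system (\ref{f:crossing}) has a solution $z$ with $P_1(z)\ne0$.

It follows that $WW_1$ vanishes on $B^n$. Its degree is $O(\la^ne)$, which contradicts (\ref{f:power}) and (\ref{f:cond}) for large $\la$.
\end{proof}

We now deduce the main theorem, by estimating the dimension of one space of functions from both sides.

\begin{proof}[Proof of Theorem \ref{t:main}]
It is enough to prove (\ref{f:main}), and we may assume $\eps\le1/3$. As $t$ is large and $t<p/2$, we have $p>d$.

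\medskip
{\it Reduction to a transversal polynomial.} Put $K=\F_p(x)$. Let $\rho$ be the dimension of the $K$--span of $\pa_1F,\dots,\pa_nF$ in the quotient space $K[y]/KF$. If $\rho=0$, then the ratio of any two nonzero coefficients of $F$, as a polynomial in $y$, has zero derivatives. Since $p>d$, these ratios are constant, and $F=F_1(x)F_2(y)$. Thus $\rho\ge1$. Number the variables so that $F,\pa_1F,\dots,\pa_\rho F$ are linearly independent over $K$. Then for every $k\le n$
\begin{equation}\label{f:PDE}
\pa_kF=\xi_{k0}F+\sum_{l=1}^\rho\xi_{kl}\,\pa_lF\,,\qquad\xi_{kl}\in K\,.
\end{equation}

Let $z=(z_1,\dots,z_n)$ be independent transcendentals, let $\K$ be the algebraic closure of $\F_p(z)$, and put
$$
\widetilde F(x',y)=F(x',z_{\rho+1},\dots,z_n,y)\,,\qquad x'=(x_1,\dots,x_\rho)\,.
$$
We check that $\widetilde F$ is transversal, with $z^*=(z_1,\dots,z_\rho)$. The polynomial $F(z,y)$ is nonconstant. It is squarefree over $\F_p(z)$ by Gauss's lemma, and over $\K$ because $p>d$. So the points with $\nabla_yF(z,y)\ne0$ are dense in its zero set. Suppose that the vectors $(\pa_lF(z,y))_{l\le\rho}$ at these points do not span $\K^\rho$. Then a nontrivial linear combination of the polynomials $\pa_lF(z,y)$, $l\le\rho$, is divisible by $F(z,y)$. Comparing degrees in $y$, we see that it is a constant multiple of $F(z,y)$. This contradicts the linear independence, so (\ref{f:transversal}) holds.

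\medskip
{\it The parameters.} Suppose that (\ref{f:main}) fails. Choose real numbers $\alpha,\beta$ with
$$
t^\eps\le\alpha\le\deg A\,,\qquad t^\eps\le\beta\le\deg B\,,\qquad\alpha^2\beta=t^{1+\eps}\,.
$$
Put
$$
\la=\lfloor t^{\eps/(4n+4)}\rfloor\,,\qquad e=\lfloor\beta/(2\la^{n+1})\rfloor\,,
$$
and let $m$ be the largest integer with $R:=2\la^me\le t/\la^n$. Then $1\le m=O(1)$ and $R>t/\la^{n+1}$. Further, put
$$
M=m\rho r\,,\qquad D=m\rho d\,,\qquad J=\lceil3nDt/\alpha\rceil\,,\qquad\tau=t+J\,.
$$
Since $\alpha\beta\le t$, we have $e\le J\ll t^{1-\eps}$. In particular $\tau\le3p/4$.

Let $u$ consist of $m\rho$ vectors of $r$ variables, and let $f(x,u)$ be the product of the values of $F(x,\cdot)$ at these vectors. Thus $\deg f\le D$. Let $\widetilde f$ be the same product for $\widetilde F$. Put $\Omega=B^{m\rho}$, and let $V\subseteq\K^\Omega$ be the span of the functions
$$
b\longmapsto\mbox{the coefficient of $x^\gamma$ in }f(x,b)^\tau\,.
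$$
Finally, let $V_e$ be the span of the products of elements of $V$ with polynomials in $u$ of degree at most $e$.

\medskip
{\it The lower bound.} Apply Proposition \ref{p:main} to $\widetilde F$, with $\rho$ in place of $n$. It shows that the functions $b\mapsto q(b)\,\pa^\gamma\widetilde f(x',b)^\tau$, where $q$ is a monomial of $\cQ_m(e)$ and $|\gamma|<R$, are linearly independent over $\K(x')$. They all lie in $\K(x')\otimes V_e$. Hence
\begin{equation}\label{f:lower}
\dim V_e\gg R^\rho e^{M-\rho}\,.
\end{equation}

\medskip
{\it The upper bound.} We have $2nDt/J<\deg A$. So by Lemma \ref{l:WS}, a polynomial of degree at most $2Dt$ is determined by its derivatives of order less than $J$ at the points of $A$. Each of its coefficients is then a fixed linear combination of these derivatives. Therefore $V$ is spanned by the functions
$$
b\longmapsto(\pa^\gamma f^\tau)(a,b)\,,\qquad a\in A\,,\quad|\gamma|<J\,.
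$$
For $|\gamma|<J$ put $c_\gamma=f^{-t}\,\pa^\gamma f^\tau$. This is a polynomial in $(x,u)$ which is divisible by $f$ and has degree at most $DJ$ in $x$. By assumption, for $a\in A$ and $b\in\Omega$ either $f(a,b)^t=1$ or $f(a,b)=0$. In both cases
$$
(\pa^\gamma f^\tau)(a,b)=c_\gamma(a,b)\,.
$$
This is the only place where the values of $F$ on $A\times B$ are used. We conclude that $\dim V_e$ is at most the dimension of the span of the polynomials $q(u)c_\gamma(a,u)$ with $\deg q\le e$.

Put $H=(D+1)J<p$. By Taylor's formula, $c_\gamma(a,u)$ is a $\K$--linear combination of the $\pa^\mu c_\gamma(z,u)$ with $|\mu|\le DJ$. Now $f^pc_\gamma=f^{p-t}\,\pa^\gamma f^\tau$, and $f^p$ has zero derivatives. So $f(z,u)^pc_\gamma(a,u)$ lies in the span of the products
$$
(\pa^{\mu}f^{p-t})(z,u)\cdot(\pa^{\mu'}f^\tau)(z,u)\,,\qquad|\mu|+|\mu'|\le H\,.
$$
By (\ref{f:PDE}), every power $f^s$ satisfies
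$$
\pa_kf^s=sm\rho\,\xi_{k0}f^s+\sum_{l=1}^\rho\xi_{kl}\,\pa_lf^s\,.
$$
By induction on the order, each derivative of $f^s$ is a $K$--linear combination of derivatives of no larger order in $x_1,\dots,x_\rho$. Hence the products above lie in the span of the derivatives of order at most $H$, at the point $(z^*,z^*)$, of
$$
G(x',x'',u)=\widetilde f(x',u)^{p-t}\,\widetilde f(x'',u)^\tau\,.
$$
Multiplication by $f(z,u)^p$ is injective on $\K[u]$, so Lemma \ref{l:upper} with $\nu=2\rho$ gives
\begin{equation}\label{f:upper}
\dim V_e\ll(J/e)^{2\rho}e^M\,.
\end{equation}

From (\ref{f:lower}) and (\ref{f:upper}) we get $Re\ll J^2\ll t^2/\alpha^2$. On the other hand, $Re\gg t\beta/\la^{2n+2}$. Therefore
$$
t^{1+\eps}=\alpha^2\beta\ll t\la^{2n+2}\le t^{1+\eps/2}\,,
$$
which is false for large $t$.
\end{proof}

\begin{remark}
The proof needs the exponent $\tau$ to be smaller than the characteristic, and some such restriction is necessary. For odd $p$ all elements of $\F_p+\F_p$ are squares in $\F_{p^2}$, so the square--root bound is sharp in that field.
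\end{remark}

Here is what Theorem \ref{t:main} says about sumsets.

\begin{corollary}\label{c:sumsets}
Let $\varphi\in\F_p[x_1,\dots,x_n]$ be nonconstant and squarefree, of degree at most $d$, and let $\G$ be a proper subgroup of order $t\ge t_0(n,d,\eps)$. If $A,B\subseteq\F_p^n$ are nonempty and
$$
A+B\subseteq\{x\in\F_p^n~:~\varphi(x)\in\G\cup\{0\}\}\,,
$$
then $A$ or $B$ lies on a hypersurface of degree at most $t^{1/3+\eps}$. In particular, for $n\ge2$ any subset of $\F_p^n$ in which all distances $\sum(a_i-a_i')^2$ are squares lies on a hypersurface of degree at most $p^{1/3+o(1)}$. For $n=1$, the Paley graph of prime order $p$ has clique number at most $p^{1/3+o(1)}$.
\end{corollary}
\begin{proof}
The irreducible factors of $\varphi(x+y)$ are the polynomials $\varphi_k(x+y)$, where $\varphi_k$ are those of $\varphi$. They are distinct, and each involves both $x$ and $y$. So Theorem \ref{t:main} applies. For the last two assertions take $B=-A$, and $\varphi=\sum x_i^2$ or $\varphi=x$.
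\end{proof}

\begin{remark}
Suppose that $r=n$ and that $A$, $B$ are in general position, in the sense that $\deg A\gg|A|^{1/n}$ and $\deg B\gg|B|^{1/n}$. Then Theorem \ref{t:main} gives $\min\{|A|,|B|\}\le t^{n/3+o(1)}$, in place of the classical threshold $p^{n/2}$.
\end{remark}

\section{The proof of Theorem \ref{t:Z}}

We combine Theorem \ref{t:main} for many primes by means of an interpolation determinant, in the manner of \cite{BP} and \cite{HB}. For $n=1$ this is essentially the larger sieve of Gallagher \cite{Gallagher}.

\begin{lemma}\label{l:sieve}
Let $X\ge3$ and $\delta\ge1$, and let $A\subset\Z^n\cap[-X,X]^n$ satisfy $\deg A\ge2\delta+1$. Let $\mathcal P$ be the set of primes $p$ with $\deg(A\bmod p)\le\delta$. Then
$$
\sum_{p\in\mathcal P}\log p\ll_n\delta\log X\,.
$$
\end{lemma}
\begin{proof}
Put $D=\deg A-1\ge2\delta$ and $S=\binom{D+n}{n}$. No nonzero polynomial of degree at most $D$ vanishes on $A$. Hence there are $a_1,\dots,a_S\in A$ such that
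$$
\Delta=\det(a_k^\gamma)_{k\le S,\,|\gamma|\le D}\ne0\,.
$$
We have $|\Delta|\le S!\,X^{DS}$, so $\log|\Delta|\ll SD\log X$.

Let $p\in\mathcal P$. Take $P\in\Z[x]$ of degree at most $\delta$ which is nonzero modulo $p$ and has all values on $A$ divisible by $p$. Put $j=\lfloor D/2\delta\rfloor\ge D/4\delta$. The polynomials $P^jx^\gamma$ with $|\gamma|\le D/2$ have degree at most $D$ and are independent modulo $p$. There are $\gg S$ of them, and their values on $A$ are divisible by $p^j$. Complete them by monomials to a basis, modulo $p$, of the polynomials of degree at most $D$. Passing to this basis multiplies $\Delta$ by an integer prime to $p$. Thus the exponent of $p$ in $\Delta$ is $\gg SD/\delta$. Summing over $p\in\mathcal P$ and comparing with the bound for $\log|\Delta|$, we get the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:Z}]
Fix $0<\eta<1/3$. For all large $p$ the reduction of $F$ is squarefree and is not of the form $F_1(x)F_2(y)$. Indeed, the restriction of $F$ to a suitable rational line has full degree and nonzero discriminant. Also, the matrix of coefficients of $F$, with rows indexed by monomials in $x$ and columns by monomials in $y$, has a nonzero $2\times2$ minor. Both properties persist modulo large primes.

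Put
$$
Y=C(\log X)^{3/(2-3\eta)}\,,\qquad\delta=Y^{1/3+\eta}\,,
$$
where $C$ is large in terms of $F$ and $\eta$. Apply Theorem \ref{t:main} to the subgroups of quadratic residues. For each prime $p$ with $p_0(F,\eta)\le p\le Y$, it shows that $A\bmod p$ or $B\bmod p$ has degree at most $\delta$. If both $\deg A$ and $\deg B$ were at least $2\delta+1$, then Chebyshev's estimate and Lemma \ref{l:sieve} would give $Y\ll\delta\log X$. This is false for large $C$. Hence
$$
\min\{\deg A,\deg B\}\ll(\log X)^{(1+3\eta)/(2-3\eta)}\,,
$$
and it remains to take $\eta$ small in terms of $\eps$.
\end{proof}

Taking $F=x+y$ and $F=\sum(x_i-y_i)^2$, we obtain two special cases. For integer distance sets in the plane a finer structure theorem is proved in \cite{GIP}.

\begin{corollary}
Let $\eps>0$ and $X\ge3$. If $A,B\subseteq\{1,\dots,X\}$ and $A+B$ consists of squares, then $\min\{|A|,|B|\}\ll_\eps(\log X)^{1/2+\eps}$. For $n\ge2$, any subset of $\Z^n\cap[-X,X]^n$ in which all Euclidean distances are integers lies on a hypersurface of degree $O_{n,\eps}\big((\log X)^{1/2+\eps}\big)$.
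\end{corollary}

\end{document}
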